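\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Oh{\mathcal O}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\D{\partial}
\newcommand\eps{\varepsilon}
\newcommand\cL{\mathcal L}
\newcommand\cE{\mathcal E}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}
\numberwithin{prop}{section}
\numberwithin{lem}{section}

\title[Inelastic scattering of Hartree solitary waves]
{Inelastic scattering of solitary waves for the Hartree equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two solitons of the gravitational Hartree equation in $\R^3$ never collide elastically: no solution is a pure two-soliton both as $t\to-\infty$ and as $t\to+\infty$. Pure means that the $L^2$ distance to a sum of modulated ground states with distinct limiting velocities is $\Oh(|t|^{-1-\delta})$. The masses, speeds, phases and impact parameter are arbitrary. The same conclusion holds for coplanar encounters of any number of solitons, and for a soliton deflected by a compactly supported or Coulomb-tailed potential, however slowly it varies. The obstruction comes from the logarithmic Coulomb phase, which we follow from the past to the future through the exponential tail of the lightest soliton.
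\end{abstract}

\maketitle

\section{Introduction}

We consider the gravitational Hartree equation
\begin{equation}\label{e:hartree}
i\D_tu=-\tfrac12\Delta u+V(x)u-\left(|x|^{-1}*|u|^2\right)u,\qquad u(0)\in H^1(\R^3;\C),
\end{equation}
where $V\in C^1(\R^3;\R)$ and, for some $Z\in\R$,
\begin{equation}\label{e:V}
V(x)=-Z/|x|\quad\text{for all large }|x|.
\end{equation}
This includes $V\equiv0$, and $V(x)=W(hx)$ with $W$ compactly supported and $h>0$ arbitrary. Solutions are global and bounded in $H^1$ \cite{caz}. Let $\eta$ be the positive radial solution \cite{lieb} of
\[
-\tfrac12\Delta\eta-\left(|x|^{-1}*\eta^2\right)\eta=-\lambda\eta,
\]
with $\lambda>0$ chosen so that $\|\eta\|_{L^2}^2=2$. For $p=(a,b,\gamma,\nu)\in\R^3\times\R^3\times\R\times\R_+$ put
\[
(g_pf)(x)=e^{i\gamma}e^{ib\cdot(x-a)}\nu^2f(\nu(x-a)).
\]
Then $g_p\eta$ is the soliton with position $a$, velocity $b$, phase $\gamma$ and mass $2\nu$.

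Up to small errors, solitons move like Newtonian particles. This is known in a slowly varying potential \cite{fty,fgjs,dv} and in the field of other distant solitons \cite{kmr,wu1}. Newtonian particles scatter without loss. It is therefore natural to ask whether the error can be only a temporary deformation, which disappears once the encounter is over. The following definition makes the question precise.

\begin{defn}
A solution $u$ of \eqref{e:hartree} is a \emph{pure $N$-soliton at $\pm\infty$} if there are $\delta>0$, numbers $\mu_j^\pm>0$, distinct vectors $v_j^\pm\in\R^3$, and functions $p_j(t)=(a_j,b_j,\gamma_j,\nu_j)(t)$, $1\le j\le N$, such that as $t\to\pm\infty$
\begin{equation}\label{e:pure}
\frac{a_j}t\to v_j^\pm,\quad b_j\to v_j^\pm,\quad\nu_j\to\mu_j^\pm,\qquad
\Big\|u(t)-\sum_{j=1}^Ng_{p_j(t)}\eta\Big\|_{L^2}=\Oh(|t|^{-1-\delta}).
\end{equation}
\end{defn}

No equation of motion is imposed on the parameters. For $V\equiv0$, Krieger-Martel-Rapha\"el \cite{kmr} ($N=2$) and Wu \cite{wu1} (all $N$) construct such a solution, in one direction of time, along every hyperbolic orbit of the $N$-body problem. (The term of order $t^{-1}$ in their ansatz is a change of scale, so it can be absorbed into $\nu_j$.) We will see that \eqref{e:pure} improves automatically to $\Oh(|t|^{-3})$.

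\begin{thm}\label{t:collision}
Let $V\equiv0$, and let $u$ be a pure $N^-$-soliton at $-\infty$ and a pure $N^+$-soliton at $+\infty$, with $N^\pm\ge1$. Suppose that $N^-,N^+\le2$, or more generally that all the velocities $v_j^\pm$ lie in one affine plane. Then $N^-=N^+=1$.
\end{thm}

In particular, none of the hyperbolic two-solitons of \cite{kmr} is a pure two-soliton in the other direction of time. Nothing is assumed about $u$ during the collision, and mass may be exchanged. The theorem covers head-on collisions, where there is no small parameter. It also covers arbitrarily distant encounters, where one expects the defect to be exponentially small in the impact parameter.

Our second theorem concerns one soliton in an external potential, the setting of Datchev-Ventura \cite{dv}.

\begin{thm}\label{t:potential}
Let $V$ satisfy \eqref{e:V}, and let $u$ be a pure $1$-soliton at both $-\infty$ and $+\infty$, with nonzero velocities. Then $Z=0$, and the soliton leaves with the velocity with which it arrived, along the same asymptotic line.
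\end{thm}

Thus every deflection is inelastic, for every value of $h$. Both theorems are consequences of a matching condition. When the velocities are nonzero, define the \emph{Coulomb phases}
\begin{equation}\label{e:sigma}
\sigma_j^\pm=\frac Z{|v_j^\pm|}+\sum_{k\ne j}\frac{2\mu_k^\pm}{|v_j^\pm-v_k^\pm|}.
\end{equation}

\begin{thm}\label{t:match}
Let $V$ satisfy \eqref{e:V}, and let $u$ be a pure $N^\pm$-soliton at $\pm\infty$ for both signs. Suppose all the $v_j^\pm$ are nonzero and lie in a plane through the origin. Let $\mu$ be the smallest of all the $\mu_j^\pm$. If $\mu_j^+=\mu$, then there is $k$ such that
\[
\mu_k^-=\mu_j^+,\qquad v_k^-=v_j^+,\qquad\sigma_k^-+\sigma_j^+=0.
\]
The same holds with $+$ and $-$ exchanged.
\end{thm}

Since gravity is attractive, the last condition fails whenever $Z=0$ and there is more than one soliton.

Newtonian motion of Hartree solitons was established by Fr\"ohlich-Tsai-Yau \cite{fty} and Fr\"ohlich-Gustafson-Jonsson-Sigal \cite{fgjs}. Following Holmer-Zworski \cite{hz}, Datchev-Ventura \cite{dv} obtained it with error $h^{2-\delta}$ up to times of order $\delta|\log h|/h$. Abou Salem-Fr\"ohlich-Sigal \cite{afs} treat fast collisions for short range nonlinearities, and Wu \cite{wu2} follows elliptic Kepler orbits for many periods. These works bound the error from above and do not decide whether it can vanish again.

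Inelasticity is known for several local equations. Martel-Merle proved it for the quartic gKdV equation in certain ranges of speeds \cite{mm1,mm2}, and Liu-Yang \cite{ly} have recently treated all speeds. Martel-Merle \cite{mm3} also treat the energy critical wave equation in dimension five. Mu\~noz \cite{mun} treats Schr\"odinger solitons in a medium with a slowly varying nonlinear coefficient. These proofs rest on the computation of a nonzero interaction term. We know of no earlier result of this kind for the Hartree equation. We take from \cite{mm2} the idea of looking for a contradiction in the exponential tail of the solution, but we compute no radiation amplitude.

The mechanism is the following. At distance $z$ from the plane of motion the solution is of size $e^{-\kappa z}$, where $\kappa$ is the decay rate of the lightest soliton. At large scales the amplitude of this tail solves a dilation invariant Cauchy-Riemann equation in the half-plane $\{(t,z):z>0\}$. Its boundary values are multiples of Dollard's phases \cite{dol}, namely $|t|^{i\sigma^+}$ for $t>0$ and $|t|^{-i\sigma^-}$ for $t<0$. By unique continuation the amplitude is homogeneous of both degrees, so $\sigma^+=-\sigma^-$. Most of the work goes into justifying this picture, since \eqref{e:pure} by itself says nothing about exponentially small tails.

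Our results have three limitations. We use the rate in \eqref{e:pure}; whether it follows from convergence alone is essentially the uniqueness question raised in \cite[Comment 4]{kmr}, which we do not address. We give no lower bound for the radiated mass. Finally, we do not treat parabolic or non-coplanar encounters.

The paper is arranged as follows.
\begin{itemize}
\item In Section \ref{s:motion} we derive the modulation equations and find the Newtonian orbit followed by a pure multi-soliton.
\item In Section \ref{s:spec} we draw two consequences from Lenzmann's spectral results \cite{len}: a Green operator in complex time, and a conserved quantity at the level of $L^2$.
\item In Section \ref{s:profiles} we construct exponentially accurate approximate solutions and estimate their tails.
\item In Section \ref{s:compare} we show that a pure multi-soliton is exponentially close to them.
\item In Section \ref{s:half} we use purity at both ends to prove a sharp decay estimate away from the plane of motion.
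\item In Section \ref{s:final} we pass to the large scale limit and prove the theorems. Appendix \ref{a:eta} records the properties of $\eta$ that we use.
\end{itemize}

\section{Effective equations of motion}\label{s:motion}

In Sections \ref{s:motion}--\ref{s:compare}, $u$ is a pure $N$-soliton at $+\infty$ with nonzero velocities. We drop the superscript $+$ and assume, as we may, that $\delta\le1/2$. Constants may depend on $u$ and $V$, but not on $t$ or on the large parameter $T$.

\subsection{Notation}
We write $\|\cdot\|$ for the $L^2$ norm and regard $L^2$ as a real Hilbert space, with
\[
\la f,g\ra=\re\int f\bar g,\qquad\omega(f,g)=\la f,ig\ra .
\]
Put $\Gamma f=|x|^{-1}*f$. Hardy's inequality gives
\begin{equation}\label{e:hardy}
\begin{gathered}
\|(\Gamma f)g\|\le2\|f\|_{L^1}\|\nabla g\|,\qquad
\|\Gamma(fg)\|_{L^\infty}\le2\|f\|\,\|\nabla g\|,\\
\|\nabla\Gamma(fg)\|_{L^\infty}\le4\|\nabla f\|\,\|\nabla g\|.
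\end{gathered}
\end{equation}
We write \eqref{e:hartree} as $\D_tu=\Xi(u)$. The letter $\chi$ denotes a smooth radial cutoff on $\R$ or $\R^3$, equal to $1$ for $|y|\le1/2$ and to $0$ for $|y|\ge1$. We set $v_0=0$, and we let $\eps_0$ be $10^{-3}$ times the smallest of the numbers $1$, $\mu_j$, and $|v_j-v_k|$ with $0\le k<j\le N$.

\subsection{Sums of solitons}
For large $t$ let $\mathcal P_t$ be the convex set of $p=(p_1,\dots,p_N)$ such that $|a_j/t-v_j|+|b_j-v_j|+|\nu_j-\mu_j|\le\eps_0$ for all $j$. For $p\in\mathcal P_t$ put
\[
Q_j=g_{p_j}\eta,\qquad Q=Q(p)=\sum_jQ_j,\qquad V_j(x)=-\frac Z{|x|}-\sum_{k\ne j}\frac{2\nu_k}{|x-a_k|}.
\]
We write $\dot p=X(p)$ for Newton's equations
\begin{equation}\label{e:newton}
\dot a_j=b_j,\quad\dot b_j=-\nabla V_j(a_j),\quad\dot\gamma_j=\tfrac12|b_j|^2+\lambda\nu_j^2-V_j(a_j),\quad\dot\nu_j=0.
\end{equation}
Derivatives in the $8N$ components of $p$ are denoted by $\D_l$. The equation for $\eta$ gives
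\begin{equation}\label{e:E}
E(p):=\Xi(Q)-\sum_lX_l\D_lQ=-i\sum_j\Theta_jQ_j,
\end{equation}
where
\[
\Theta_j=V-\Gamma(|Q|^2-|Q_j|^2)-V_j(a_j)-\nabla V_j(a_j)\cdot(x-a_j).
\]
For $|x-a_j|\le\eps_0t$, the first two terms add up to $V_j+\Oh(e^{-ct})$ by \eqref{e:shell}, and Taylor's formula applies. Elsewhere they are bounded. Hence
\begin{equation}\label{e:Theta}
|\Theta_j|\lesssim t^{-2}\la x-a_j\ra^2,\qquad|\nabla_p^n\Theta_j|\lesssim t^{-3}\la x-a_j\ra^3,\qquad\|\nabla_p^nE\|\lesssim t^{-3}\quad(0\le n\le2).
\end{equation}
We also have $\Xi(Q+w)=\Xi(Q)+\mathcal A(p)w+\mathcal N(p,w)$, where
\begin{align*}
\mathcal A(p)w&=-i\left(-\tfrac12\Delta+V-\Gamma|Q|^2\right)w+\sum_{j,k}B_{jk}w,& B_{jk}w&=2i\,\Gamma(\re\bar Q_jw)\,Q_k,\\
\mathcal N(p,w)&=i\,\Gamma(|w|^2)Q+i\,(\Gamma\varrho)w,&\varrho&=2\re\bar Qw+|w|^2.
\end{align*}

\subsection{Modulation}
Let $U\in C([T,\infty);H^1)\cap C^1([T,\infty);H^{-1})$ solve $\D_tU=\Xi(U)+f$ with $f\in C([T,\infty);L^2)$. Suppose that $U$ satisfies \eqref{e:pure} with parameters $\tilde p$.

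Up to $\Oh(e^{-ct})$, the matrix $\omega(\D_kQ,\D_lQ)$ is block diagonal. Each block is the nondegenerate symplectic form of the soliton manifold \cite[Section 2]{dv}, so the matrix is uniformly invertible on $\mathcal P_t$. For large $T$, the implicit function theorem gives a decomposition
\begin{equation}\label{e:decomp}
U=Q(p)+w,\qquad\omega(w,\D_lQ(p))=0\ \text{ for all }l,\qquad|p-\tilde p|+\|w\|\lesssim\|U-Q(\tilde p)\|,
\end{equation}
where phases are compared modulo $2\pi$. It is unique modulo $2\pi$ among decompositions with small $w$, so we may take $p\in C^1$. With $m=\dot p-X(p)$,
\begin{equation}\label{e:w}
\D_tw=\mathcal A(p)w+E(p)+\mathcal N(p,w)-\sum_lm_l\D_lQ+f.
\end{equation}

\begin{lem}\label{l:mod}
We have $|m|\lesssim t^{-3}+\|w\|^2+\|f\|$. If $f=0$, and primes refer to a second such function with $\|w'\|\lesssim t^{-3}$, then
\begin{equation}\label{e:dm}
|m-m'|\lesssim t^{-3}|p-p'|+t^{-1-\delta}\|w-w'\|+\|f'\|.
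\end{equation}
\end{lem}

\begin{proof}
Differentiating \eqref{e:E} gives
\[
\mathcal A\D_lQ=\D_lE+\sum_k\big(X_k\D_k\D_lQ+(\D_lX_k)\D_kQ\big).
\]
Also $\omega(\mathcal Aw,\D_lQ)=-\omega(w,\mathcal A\D_lQ)$. The time derivative of the orthogonality conditions is therefore
\[
\sum_km_k\big[\omega(\D_kQ,\D_lQ)-\omega(w,\D_k\D_lQ)\big]=\omega(E+\mathcal N+f,\D_lQ)-\omega(w,\D_lE).
\]
By \eqref{e:hardy}, $\omega(\mathcal N,\D_lQ)$ is the sum of a quadratic and a cubic form in $w$, which are bounded on $L^2$ together with their $p$-derivatives. Using \eqref{e:Theta} we get $m=\mathcal M(p,w)+\Oh(\|f\|)$, where $\mathcal M$ and $\nabla_p\mathcal M$ are $\Oh(t^{-3}+\|w\|^2)$ and $\nabla_w\mathcal M=\Oh(t^{-3}+\|w\|)$. For \eqref{e:dm}, compare both $\mathcal M(p,w)$ and $\mathcal M(p',w')$ with $\mathcal M(p,w')$.
\end{proof}

\subsection{The Newtonian orbit}
From now on $p,w,m$ refer to $u$, so that $m=\Oh(t^{-2-2\delta})$. Integrating from infinity gives $\nu_j=\mu_j+\Oh(t^{-1-2\delta})$ and $b_j=v_j+\Oh(t^{-1})$, and hence $a_j=v_jt+\Oh(\log t)$. It follows that $\dot b_j=c_jt^{-2}+\Oh(t^{-2-\delta})$, where
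\begin{equation}\label{e:cj}
c_j=-\frac{Zv_j}{|v_j|^3}-\sum_{k\ne j}\frac{2\mu_k(v_j-v_k)}{|v_j-v_k|^3}.
\end{equation}
Integrating again, we find constants $d_j,\theta_j$ such that
\begin{equation}\label{e:asympt}
\begin{gathered}
b_j=v_j-c_j/t+\Oh(t^{-1-\delta}),\qquad a_j=v_jt-c_j\log t+d_j+\Oh(t^{-\delta}),\\
\gamma_j=\left(\tfrac12|v_j|^2+\lambda\mu_j^2\right)t+(\sigma_j-v_j\cdot c_j)\log t+\theta_j+\Oh(t^{-\delta}).
\end{gathered}
\end{equation}

We will use complex times in the sector
\[
\Sigma_T=\{T+re^{i\theta}:r\ge0,\ |\theta|\le\pi/4\}.
\]
A function is called holomorphic on $\Sigma_T$ if it is continuous there and holomorphic in the interior. Suppose $t\in\Sigma_T$ and $\xi\in\C^3$, with $\xi/t$ within $10\eps_0$ of some $v_j-v_k$, $j\ne k$. We then read $|\xi|^{-1}$ as $t^{-1}((\xi/t)\cdot(\xi/t))^{-1/2}$. This continuation is holomorphic and harmonic in $\xi$, and its $n$th derivatives are $\Oh(|t|^{-1-n})$.

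\begin{lem}\label{l:orbit}
There is a solution $p^0$ of \eqref{e:newton} with $\nu_j^0=\mu_j$ which satisfies \eqref{e:asympt} with the same $d_j,\theta_j$. For large $T$, the $a_j^0$ extend holomorphically to $\Sigma_T$, with $a_j^0=v_jt+\Oh(\log|t|)$.
\end{lem}

\begin{proof}
Write $a_j^0=v_jt-c_j\log t+d_j+\rho_j$ and solve
\[
\rho_j(t)=\int_t^{t+\infty}(s-t)\left[-\nabla V_j(a_j^0(s))-c_js^{-2}\right]ds
\]
among holomorphic functions with $|\rho_j|\le|t|^{-1/2}$ which are real for real $t$. The bracket is $\Oh(|s|^{-3}\log|s|)$, and its Lipschitz constant in $\rho$ is $\Oh(|s|^{-3})$. The map is thus a contraction for large $T$. The phases are found by integration.
\end{proof}

\section{Spectral estimates}\label{s:spec}

The flow linearized at $\eta$ is $\D_tw=Aw$, where
\[
A=-i\cL,\qquad\cL w=L_-w-2\eta\,\Gamma(\eta\re w),\qquad L_-=-\tfrac12\Delta+\lambda-\Gamma\eta^2.
\]
Let $P$ be the symplectic projection onto the real span of $\D_{x_k}\eta$, $ix_k\eta$, $i\eta$ and $(2+x\cdot\nabla)\eta$, and let $P_c=1-P$. We have
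\[
A\D_{x_k}\eta=A(i\eta)=0,\qquad A(ix_k\eta)=-\D_{x_k}\eta,\qquad A(2+x\cdot\nabla)\eta=2i\lambda\eta,
\]
and $\omega(Af,g)=-\omega(f,Ag)$. Hence $AP=PA$, $A^2P=0$, and
\begin{equation}\label{e:AP}
\|APf\|_{H^1}\lesssim|\omega(f,i\eta)|+|\omega(f,\nabla\eta)|.
\end{equation}
The only nonelementary spectral fact we need is the following consequence of Lenzmann's nondegeneracy theorem \cite[Theorem 4]{len}; see also \cite[Proposition 3.1]{dv}.

\begin{prop}\label{p:len}
There is $c>0$ such that $\la\cL w,w\ra\ge c\|w\|_{H^1}^2$ for all $w\in P_cH^1$.
\end{prop}

\subsection{A Green operator in complex time}
We identify the complexification of the real space $H^1$ with $\mathcal H=H^1\times H^1$, by means of $w\mapsto(w,\bar w)$. Real polynomial maps of $w$ extend to $\mathcal H$ on replacing $\bar w$ by the second component $w^*$. We call a function $\Sigma_T\to\mathcal H$ \emph{real} if $w^*=\bar w$ for real $t$. For holomorphic functions on $\Sigma_T$ put
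\begin{gather*}
\|\phi\|_*=\sup|t|^3\|\phi(t)\|_{\mathcal H},\\
[f]=\sup\left(|t|^3\|f(t)\|_{\mathcal H}+|t|^4\|Pf(t)\|_{\mathcal H}+|t|^5\|APf(t)\|_{\mathcal H}\right).
\end{gather*}

\begin{lem}\label{l:green}
There is a linear operator $\mathcal G$, preserving holomorphy and reality, such that $(\D_t-A)\mathcal Gf=f$ and $\|\mathcal Gf\|_*\le C[f]$, with $C$ independent of $T\ge1$.
\end{lem}

\begin{proof}
The operator $A$ is a bounded perturbation of $i\Delta/2$ on $H^1$, so it generates a group there. This group preserves $P_cH^1$ and $\la\cL\cdot,\cdot\ra$. By Proposition \ref{p:len} and Stone's theorem, $A=i\Omega$ on $P_c\mathcal H$, with $\Omega$ self-adjoint for an equivalent norm. The inequality $\la\cL w,w\ra\le\|Aw\|\,\|w\|$ shows that $|\Omega|\ge c>0$. Let $\Pi_\pm=1_{\pm\Omega>0}P_c$ and
\[
\mathcal Gf(t)=-\int_t^{t+\infty}(1+(t-s)A)Pf(s)\,ds-\sum_\pm\int_t^{t+e^{\mp i\pi/4}\infty}e^{i(t-s)\Omega}\Pi_\pm f(s)\,ds.
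\]
The three rays lie in $\Sigma_T$, and $|s|^2\ge|t|^2+|s-t|^2$ on them. On the two oblique rays, $\|e^{i(t-s)\Omega}\Pi_\pm\|\lesssim e^{-c|s-t|/\sqrt2}$. This gives the bound and the holomorphy. Differentiation gives the equation, first after a bounded spectral truncation of $\Omega$ and then in general because $\Omega$ is closed. Conjugation exchanges $\Pi_+$ with $\Pi_-$ and exchanges the two oblique rays, so reality is preserved.
\end{proof}

Integrating different spectral components along different rays is classical in the theory of irregular singular points \cite{was}. For the use of complex variables to study radiation beyond all orders, see \cite{sk}.

\subsection{A conserved quantity in $L^2$}
The energy $\la\cL w,w\ra$ depends on the frame of the soliton. With several solitons it must be cut off, which produces errors of the nonintegrable relative size $1/t$. We use instead the number of quasiparticles of Bogoliubov's theory. It agrees with the $L^2$ norm far from the soliton and needs no cutoff.

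\begin{lem}\label{l:K}
There is a symmetric real-linear operator $K$ on $L^2$ such that $\la x\ra^2K\la x\ra^2$ is bounded from $L^2$ to $H^1$, and
\begin{equation}\label{e:K}
\la Aw,(1+K)w\ra=0\quad(w\in H^1),\qquad\la(1+K)w,w\ra\ge c\|P_cw\|^2\quad(w\in L^2).
\end{equation}
\end{lem}

\begin{proof}
The operator $\tilde\cL=P_c^*\cL P_c+P^*P$ is coercive on all of $H^1$. Put $\tilde A=-i\tilde\cL$; then $\tilde AP_c=AP_c$. As in the previous proof, $\tilde A$ is skew-adjoint and invertible on $H^1$ with the inner product $\la\tilde\cL\cdot,\cdot\ra$. Its domain is $H^3$.

Let $A_0=-iH$, where $Hw=L_-w+\eta\int\eta w$. The operator $H$ is complex-linear and positive definite (Appendix \ref{a:eta}). The difference $B=\tilde A-A_0$ is the sum of $2i\eta\,\Gamma(\eta\re\,\cdot)$ and a finite rank operator with rapidly decreasing smooth kernel. Thus $\la x\ra^2B\la x\ra^2\colon L^2\to H^1$ is bounded.

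For real $s$, the resolvents $R(s)=(s-\tilde A)^{-1}$ on $H^1$ and $R_0(s)=(s-A_0)^{-1}$ on $L^2$ are $\Oh(\la s\ra^{-1})$. Moreover $R(s)\colon H^1\to H^3$ is uniformly bounded. Conjugation by $\la\eps x\ra^2$ changes $\tilde A$ by an operator $H^3\to H^1$ whose norm tends to $0$ with $\eps$. A Neumann series now gives the first of the bounds
\[
\|\la x\ra^2R(s)\la x\ra^{-2}\|_{H^1\to H^1}\lesssim\la s\ra^{-1},\qquad\|\la x\ra^{-2}R_0(s)\la x\ra^2\|_{L^2\to L^2}\lesssim\la s\ra^{-1}.
\]
The second follows in the same way, after taking adjoints.

By the spectral theorem, $\pi^{-1}\int_{-n}^nR(s)\,ds$ converges strongly to $J=\tilde A|\tilde A|^{-1}$. The corresponding limit for $R_0$ is $-i$. Therefore
\[
G:=iJ=1+\frac i\pi\int_\R R(s)BR_0(s)\,ds,
\]
and $G-1$ has the mapping property required of $K$. Since $G=\tilde\cL|\tilde A|^{-1}$, it is symmetric and nonnegative. It is invertible on $L^2$ because $J^2=-1$, so $G\ge c>0$. Finally, $\la G\tilde Aw,w\ra=\la\tilde\cL Jw,w\ra=0$ for $w\in H^3$. We define $K$ by $1+K=P_c^*GP_c$. The identity in \eqref{e:K} extends to $H^1$ by density.
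\end{proof}

\section{Exponentially accurate profiles}\label{s:profiles}

In this section all parameters are those of the orbit $p^0$, and $a_{jk}=a_j-a_k$. Let $\eta_j=\mu_j^2\eta(\mu_j\cdot)$. We write $A_j,P_j,\mathcal G_j$ for the operators of Section \ref{s:spec} rescaled to $\eta_j$. Profiles accurate to any power of $1/t$ are constructed in \cite{kmr,wu1}, and \cite{wu2} reaches exponential accuracy for elliptic orbits by optimal truncation. We use holomorphy in time instead, because it also controls the tails.

Fix a large $T$ and put $\ell=\eps_0T$. In the frame of the $j$th soliton we consider the model equation
\begin{equation}\label{e:model}
i\D_t\psi_j=\left(-\tfrac12\Delta+\lambda\mu_j^2-\Gamma(\psi_j\psi_j^*)+\Psi_j^0+\Psi_j^1\right)\psi_j,
\end{equation}
together with the same equation for $\psi_j^*$ with $-i\D_t$ on the left. Here
\begin{align*}
\Psi_j^0&=\chi(y/\ell)\big[V_j(a_j+y)-V_j(a_j)-\nabla V_j(a_j)\cdot y\big],\\
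\Psi_j^1&=-\chi(y/\ell)\sum_{k\ne j}\int\Big(\frac1{|a_{jk}+y-y'|}-\frac1{|a_{jk}+y|}\Big)\chi(y'/\ell)\,(\psi_k\psi_k^*-\eta_k^2)(y')\,dy'.
\end{align*}
The first potential is the tidal field of the point masses. The second is the field produced by the deformation of the other solitons.

\begin{lem}\label{l:model}
For large $T$, the system \eqref{e:model} has a real holomorphic solution $\psi_j=\eta_j+\phi_j$ on $\Sigma_T$, with $\|\phi_j\|_*\le C$ and $C$ independent of $T$.
\end{lem}

\begin{proof}
Let $I=\operatorname{diag}(i,-i)$ be the extension to $\mathcal H$ of multiplication by $i$. We solve
\[
\phi_j=\mathcal G_j\left(\mathcal N_j(\phi_j)-I(\Psi_j^0+\Psi_j^1)(\eta_j+\phi_j)\right)
\]
in a ball $\|\phi\|_*\le M$. Here $\mathcal N_j$ collects the quadratic and cubic terms, which are bounded on $\mathcal H$ by \eqref{e:hardy}. We have
\[
|\Psi_j^0|+|\nabla\Psi_j^0|\lesssim|t|^{-3}\min(\la y\ra,\ell)^2\lesssim|t|^{-1}.
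\]
The kernel in $\Psi_j^1$ is $\Oh(|t|^{-2}|y'|)$, and its $y$-gradient is $\Oh(|t|^{-3}|y'|)$. Since $\ell\|\phi\|\le1$ for large $T$, it follows that $\Psi_j^1=\chi(y/\ell)\Upsilon_j(y)$ with
\[
|\Upsilon_j|\lesssim M|t|^{-5},\qquad|\nabla\Upsilon_j|\lesssim M|t|^{-6}.
\]

The bracket in $\Psi_j^0$ is harmonic and vanishes to second order at $0$. On each sphere centered at $0$ it is therefore orthogonal to constant and linear functions. Hence $P_j(I\Psi_j^0\eta_j)=0$, and $[I\Psi_j^0\eta_j]\le C$.

The term $I\Psi_j^0\phi_j$ is $\Oh(M|t|^{-4})$ in $\mathcal H$. Its image under $P_j$ is $\Oh(M|t|^{-6})$, because $P_j$ has a rapidly decreasing kernel. The term $I\Psi_j^1\eta_j$ is $\Oh(M|t|^{-5})$. Its image under $A_jP_j$ is $\Oh(M|t|^{-6})$, by \eqref{e:AP} and because $\int\chi(y/\ell)\eta_j\nabla\eta_j=0$. The remaining terms are $\Oh(M^2|t|^{-6})$.

Thus every term which depends on $\phi$ has $[\,\cdot\,]\le C_M/T$. These terms are polynomial in $\phi$, and the same estimates bound their Lipschitz constants by $C_M/T$. Choosing first $M$ and then $T$ large gives a contraction.
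\end{proof}

In imaginary time \eqref{e:model} is a heat equation. This gives a bound on $\phi_j$ relative to $\eta_j$.

\begin{lem}\label{l:tail}
There are $C,c>0$ such that for real $t\ge2T$ and $0<\beta\le1/4$,
\begin{equation}\label{e:tail}
|\phi_j(t,y)|\le C(\beta+t^{-3})\eta_j(y)+\rho(t,y),\qquad\|\rho(t)\|\le Ce^{-c\beta t}.
\end{equation}
Moreover $\|\psi_j(t)\|_{H^1(|y|\ge R)}\le Ce^{-cR}$ for $1\le R\le t$.
\end{lem}

\begin{proof}
Let $H_j=-\frac12\Delta+\lambda\mu_j^2-\Gamma\eta_j^2$, and let $\psi^\sharp(s)=\psi_j(t+i\beta t-is)$ for $0\le s\le\beta t$. Then $\D_s\psi^\sharp=-(H_j+\mathcal W)\psi^\sharp$, where $\mathcal W$ is a complex potential with $\|\mathcal W\|_{L^\infty}\le C/t$. The semigroup $e^{-sH_j}$ preserves positivity. Estimating the Dyson series term by term, we obtain the pointwise bound
\[
\big|\psi_j(t)-e^{-\beta tH_j}\psi^\sharp(0)\big|\le(e^{C\beta}-1)\,e^{-\beta tH_j}|\psi^\sharp(0)|.
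\]
Up to $\Oh(e^{-cs})$ in operator norm, $e^{-sH_j}$ is the orthogonal projection onto $\eta_j$. Since $\|\psi^\sharp(0)-\eta_j\|\lesssim t^{-3}$, this proves \eqref{e:tail}.

With $\beta=1/4$ we get the last claim in $L^2$. Cauchy's estimate for $\D_t\psi_j$ and \eqref{e:model} bound $\psi_j(t)$ in $H^2$, and interpolation gives the claim in $H^1$.
\end{proof}

For real $t\ge2T$ define
\[
\tilde\psi_j=\chi\Big(\frac y{\eps_0t}\Big)\psi_j,\qquad U_T(t,x)=\sum_je^{i\gamma_j}e^{ib_j\cdot(x-a_j)}\tilde\psi_j(t,x-a_j).
\]

\begin{prop}\label{p:approx}
For $t\ge2T$,
\[
\|U_T-Q(p^0)\|_{H^1}\lesssim t^{-3},\qquad\|\D_tU_T-\Xi(U_T)\|\lesssim e^{-cT}t^{-3}.
\]
\end{prop}

\begin{proof}
The first bound follows from Lemma \ref{l:model}. The summands of $U_T$ have disjoint supports, on which $V=-Z/|x|$. By \eqref{e:newton}, in the $j$th frame \eqref{e:hartree} takes the form \eqref{e:model} for $\tilde\psi_j$, with $\Psi_j^0+\Psi_j^1$ replaced by
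\begin{equation}\label{e:true}
V(a_j+y)-\sum_{k\ne j}(\Gamma|\tilde\psi_k|^2)(a_{jk}+y)-V_j(a_j)-\nabla V_j(a_j)\cdot y.
\end{equation}
By Lemma \ref{l:tail}, the derivatives of the cutoff and the difference $\Gamma(|\psi_j|^2-|\tilde\psi_j|^2)$ contribute $\Oh(e^{-ct})$.

For real $t$ the potential in \eqref{e:model} is real. Hence $\|\psi_k\|^2$ is constant, and it equals its limit $2\mu_k$. Consequently $\int\chi(y'/\eps_0t)^2(|\psi_k|^2-\eta_k^2)\,dy'=\Oh(e^{-ct})$. Together with \eqref{e:shell}, this shows that for $|y|\le\eps_0t$ the potential \eqref{e:true} is given, up to $\Oh(e^{-ct})$, by the formula for $\Psi_j^0+\Psi_j^1$ with two changes. The factor $\chi(y/\ell)$ is replaced by $1$, and $\chi(y'/\ell)$ is replaced by $\chi(y'/\eps_0t)^2$.

These changes involve only $y$ or $y'$ in $S=\{\ell/2\le|y|\le\eps_0t\}$. The resulting error is bounded by a constant times
\[
t^{-3}\big\||y|^2\psi_j\big\|_{L^2(S)}+t^{-2}\sum_k\|\phi_k\|\,\big\||y|(|\psi_k|+\eta_k)\big\|_{L^2(S)},
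\]
which is $\Oh(e^{-cT}t^{-3})$ by Lemma \ref{l:tail}.
\end{proof}

\section{Reparametrized evolution and the tails of a pure multi-soliton}\label{s:compare}

Write $Q_j^0$ for the solitons with parameters $p^0$, and $Q^0$ for their sum. Besides \eqref{e:asympt}, the next proposition is all that we carry forward to the last two sections.

\begin{prop}\label{p:tails}
We have $\|u(t)-Q^0(t)\|=\Oh(t^{-3})$. For each $\beta>0$ there is $c_\beta>0$ such that, for large $t$,
\begin{equation}\label{e:tails}
|u-Q^0|\le\beta\sum_j|Q_j^0|+\rho,\qquad\|\rho(t)\|\le e^{-c_\beta t}.
\end{equation}
\end{prop}

This follows from Proposition \ref{p:approx}, from \eqref{e:tail} with $\beta$ replaced by a small multiple of itself, and from the next lemma, all used with $T=t/2$.

\begin{lem}\label{l:compare}
For large $T$, $\sup_{t\ge2T}\|u(t)-U_T(t)\|\lesssim e^{-cT}$.
\end{lem}

\begin{proof}
Decompose $U_T=Q(p')+w'$ as in \eqref{e:decomp}, and put $\eps=e^{-cT}$. By Proposition \ref{p:approx} and Lemma \ref{l:mod},
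\[
|p'-p^0|+\|w'\|_{H^1}+|m'|\lesssim t^{-3},\qquad\|f'\|\lesssim\eps t^{-3}.
\]
Let
\[
r=w-w',\qquad q=|a-a'|+|\gamma-\gamma'|+t|b-b'|+t|\nu-\nu'|.
\]
By Lemma \ref{l:orbit}, $q\to0$ as $t\to\infty$. The numbers $r_*=\sup_{t\ge2T}t^{1+\delta}\|r\|$ and $q_*=\sup_{t\ge2T}q$ are finite, and it suffices to show that they are $\Oh(\eps)$.

Subtract the two equations \eqref{e:w}. We have $\|(\mathcal A(p)-\mathcal A(p'))w'\|\lesssim t^{-3}q$ and
\begin{multline*}
\mathcal N(p,w)-\mathcal N(p',w')=i(\Gamma\varrho)r+i\Gamma(\varrho-\varrho')w'\\
+i\Gamma(|w|^2-|w'|^2)Q(p)+i\Gamma(|w'|^2)(Q(p)-Q(p')).
\end{multline*}
Using \eqref{e:hardy}, \eqref{e:Theta} and \eqref{e:dm}, we obtain
\begin{equation}\label{e:r}
\D_tr=\mathcal A(p)r+i(\Gamma\varrho)r+S,\qquad\|S\|\lesssim t^{-1-\delta}\|r\|+t^{-3}(q+\eps),
\end{equation}
where $\varrho$ is real and $\|\varrho\|_{L^1}\lesssim t^{-1-\delta}$. The orthogonality conditions give
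\begin{equation}\label{e:orth}
|\omega(r,\D_lQ(p))|=|\omega(w',\D_lQ(p)-\D_lQ(p'))|\lesssim t^{-3}q.
\end{equation}

With $K$ from Lemma \ref{l:K} and $r_j=g_{p_j}^{-1}r$, define
\[
\mathcal I=\|r\|^2+\sum_j\nu_j\la Kr_j,r_j\ra.
\]
Restricting $r$ to the ball $|x-a_j|\le\eps_0t$ in the $j$th summand changes it by $\Oh(t^{-2})\|r\|^2$. These balls are disjoint, and $\|g_{p_j}f\|^2=\nu_j\|f\|^2$. So \eqref{e:K} and \eqref{e:orth} imply
\begin{equation}\label{e:coercive}
\|r\|^2\le C\mathcal I+Ct^{-6}q^2,\qquad|\mathcal I|\lesssim\|r\|^2.
\end{equation}
We claim that
\begin{equation}\label{e:dI}
|\dot{\mathcal I}|\lesssim\mathcal R:=t^{-1-\delta}\|r\|^2+t^{-3}(q+\eps)\|r\|.
\end{equation}

Real potentials do not contribute to the derivative of $\|r\|^2$. Thus
\[
\tfrac12\D_t\|r\|^2=\sum_j\nu_j^3\la Ar_j,r_j\ra+\sum_{j\ne k}\la B_{jk}r,r\ra+\la S,r\ra.
\]
For $j\ne k$, Taylor's formula and Hardy's inequality give
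\[
\big\|\left(|x-y|^{-1}-|x-a_j|^{-1}\right)Q_k\big\|_{L^2_x}\lesssim t^{-2}\la y-a_j\ra^2.
\]
Hence $\|B_{jk}r\|\lesssim t^{-1}|\la r,Q_j\ra|+t^{-2}\|r\|$. Since $\D_{\gamma_j}Q=iQ_j$, the quantity $\la r,Q_j\ra$ is controlled by \eqref{e:orth}. Therefore
\begin{equation}\label{e:d1}
\tfrac12\D_t\|r\|^2=\sum_j\nu_j^3\la Ar_j,r_j\ra+\Oh(\mathcal R).
\end{equation}

In the frame of the $j$th soliton, \eqref{e:r} reads
\[
\D_tr_j=\nu_j^2Ar_j+Y_jr_j+g_{p_j}^{-1}\Big(-i\Theta_jr+\sum_{(k,l)\ne(j,j)}B_{kl}r+i(\Gamma\varrho)r+S\Big).
\]
Here $Y_j$ is a combination of $\D_{y_k}$, $iy_k$, $i$ and $2+y\cdot\nabla$ with coefficients $\Oh(|m|)$. We pair this equation with $Kr_j$. This is legitimate, and yields $\frac12\D_t\la Kr_j,r_j\ra$, because $K$ is symmetric and $\|\la y\ra^2Kr_j\|_{H^1}\lesssim\|r\|$.

The term with $Y_j$ contributes $\Oh(|m|)\|r\|^2$, as does the derivative of the factor $\nu_j$. The terms with $\Theta_j$ and with $B_{kk}$, $k\ne j$, contribute $\Oh(t^{-2})\|r\|^2$, by \eqref{e:Theta} and the weight. The terms $B_{kl}$ with $k\ne l$ were estimated above. The term with $\Gamma\varrho$ contributes $\Oh(t^{-1-\delta})\|r\|^2$, by \eqref{e:hardy} applied to $(\Gamma\varrho)g_{p_j}Kr_j$. Thus
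\[
\tfrac12\D_t\big(\nu_j\la Kr_j,r_j\ra\big)=\nu_j^3\la Ar_j,Kr_j\ra+\Oh(\mathcal R).
\]
When we add \eqref{e:d1}, the main terms cancel by \eqref{e:K}. This proves \eqref{e:dI}.

Integrate \eqref{e:dI} from infinity and use \eqref{e:coercive}. This gives
\[
r_*^2\lesssim T^{-3}q_*^2+T^{-\delta}r_*^2+T^{-1+\delta}(q_*+\eps)r_*,
\]
so $r_*\lesssim q_*+\eps$. By \eqref{e:dm}, $|m-m'|\lesssim t^{-2-2\delta}(q_*+\eps)$. By \eqref{e:newton}, the derivatives of $\nu-\nu'$ and $b-b'$ obey the same bound. Integrating these, we see that the derivatives of $a-a'$ and $\gamma-\gamma'$ are $\Oh(t^{-1-2\delta})(q_*+\eps)$. A second integration gives $q_*\lesssim T^{-2\delta}(q_*+\eps)$. Hence $q_*+r_*\lesssim\eps$.
\end{proof}

\section{Decay in a half-space}\label{s:half}

We now assume the hypotheses of Theorem \ref{t:match}. The preceding results apply at $-\infty$ as well, since $\bar u(-t)$ is also a solution. Choose coordinates $x=(x',z)$ in which the velocities lie in $\{z=0\}$. By \eqref{e:cj} the $c_j^\pm$ lie in this plane too, so the solitons stay at a bounded distance from it. Put
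\[
\kappa=\mu\sqrt{2\lambda},\qquad\alpha=\frac2{\sqrt{2\lambda}},\qquad\Phi=V-\Gamma|u|^2.
\]
We treat $u$ as a solution of the linear equation $(i\D_t+\frac12\Delta)u=\Phi u$. By \eqref{e:hardy}, $\Phi$ and $\nabla\Phi$ are bounded. The goal of this section is to show that, on average, $u$ decays in $z$ like the lightest soliton, even during the collision.

\begin{prop}\label{p:sharp}
For each $L>0$ and all large $R$,
\[
\int_{|t|\le LR}\int_{R\le z\le2R}e^{2\kappa z}|u|^2\,dx\,dt\le C_LR^{2\alpha+1}.
\]
\end{prop}

\subsection{Preliminary decay}
Let $n(t,R)=\|u(t)\|_{L^2(z>R)}$. By \eqref{e:tails} and \eqref{e:eta} there is $c_0>0$ such that
\begin{equation}\label{e:n}
n(t,R)\lesssim R^{\alpha-1/2}e^{-\kappa R}+e^{-c_0|t|},\qquad t\in\R,\ R\ge1.
\end{equation}

\begin{lem}\label{l:rapid}
The function $M(R)=\sup_tn(t,R)$ is $\Oh(R^{-\infty})$, and $|\Phi|\le C_\Phi/z$ for $z\ge1$.
\end{lem}

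\begin{proof}
Splitting the density at height $R$ and using \eqref{e:hardy}, we find
\begin{equation}\label{e:Phi}
|\Phi|\lesssim R^{-1}+M(R)\quad\text{for }z\ge2R.
\end{equation}
So the second claim follows from the first. If $\chi_R(z)$ is a smooth step from $0$ at $R/2$ to $1$ at $R$, then $\|\chi_Ru(t)\|$ has Lipschitz constant $\Oh(1/R)$ in $t$. Using \eqref{e:n} for $|t|\ge\sqrt R$, we conclude that $M(R)\lesssim R^{-1/2}$.

To improve this we estimate negative frequencies from the past and positive frequencies from the future, as in Kenig-Ponce-Vega \cite{kpv}. Let $t_0=R^{1/4}$ and
\[
\Pi(\xi)=\pi^{-1/2}\int_{\sqrt{t_0}\,\xi}^\infty e^{-r^2}dr,
\]
so that $\Pi(\xi)+\Pi(-\xi)=1$. For $0\le s\le2t_0$, the entire function $\Pi(\xi)e^{-is\xi^2/2}$ is bounded by $1$ on the real axis. On the line $\im\xi=t_0^{-1/2}$ it is bounded by $e\,\Pi(\re\xi)e^{s\re\xi/\sqrt{t_0}}\le C$. Conjugating by $e^{z/\sqrt{t_0}}$, we obtain
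\[
\|\Pi(D_z)e^{is\Delta/2}f\|_{L^2(z>4R)}\le\|f\|_{L^2(z>2R)}+Ce^{-2R/\sqrt{t_0}}\|f\|.
\]
The same holds for $\Pi(-D_z)$ when $-2t_0\le s\le0$.

For $|t|\le t_0$, apply Duhamel's formula from time $-t_0$ to $\Pi(D_z)u(t)$, and from time $t_0$ to $\Pi(-D_z)u(t)$. For $|t|\ge t_0$ use \eqref{e:n}. With \eqref{e:Phi} this gives
\[
M(4R)\lesssim t_0\left(R^{-1}+M(R)\right)M(R)+\Oh(R^{-\infty})\lesssim R^{-1/4}M(R)+\Oh(R^{-\infty}),
\]
and the lemma follows by iteration.
\end{proof}

Let $\cE(t,z)=\int(|u|^2+|\D_zu|^2)\,dx'$, and fix any $L\ge\max(1,3\kappa/c_0)$.

\begin{lem}\label{l:squares}
Let $S$ be the unit square centered at $(t_0,z_0)$, with $z_0$ large. Then $\iint_S\cE=\Oh(z_0^{-\infty})$, uniformly in $t_0$. If $|t_0|\ge Lz_0$, then $\iint_S\cE\lesssim z_0^{2\alpha-1}e^{-2\kappa z_0}$.
\end{lem}

\begin{proof}
Let $g(z)$ vanish for $z\le z_0-1$ and satisfy $g''=\chi(z-z_0)$. Integrate the virial identity
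\[
\D_t^2\int g|u|^2=\int g''|\D_zu|^2-\tfrac14g''''|u|^2-g'(\D_z\Phi)|u|^2
\]
against $\chi(t-t_0)$. This yields
\[
\iint_S\cE\lesssim\sup_{|t-t_0|\le1}\int(z-z_0+2)_+|u|^2\,dx=\sup_{|t-t_0|\le1}\int_{z_0-2}^\infty n(t,R)^2\,dR.
\]
The first claim now follows from Lemma \ref{l:rapid}. That lemma and \eqref{e:n} also give $n(t,R)^2\lesssim R^{2\alpha-1}e^{-2\kappa R}+R^{-2}e^{-c_0|t|}$, which proves the second.
\end{proof}

\subsection{A Carleman estimate}
We carry the bound of Lemma \ref{l:squares} from $|t|\ge Lz$ into the cone $|t|\le Lz$. The method is a positive commutator argument with exponential weights, in the tradition of Froese-Herbst \cite{fh} and Escauriaza-Kenig-Ponce-Vega \cite{ekpv}. For large $z_1$ let
\[
\mathcal C=\{z\ge z_1,\ |t|\le2Lz\},\qquad\mathcal B=\{(t,z)\in\mathcal C:z\le2z_1\text{ or }|t|\ge Lz\}.
\]
For a smooth real function $\varphi(t,z)$ with $\varphi_z>0$, put $\xi=-\varphi_t/\varphi_z$ and
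\[
q_\varphi=\varphi_{tt}+2\xi\varphi_{tz}+(\xi^2+\varphi_z^2)\varphi_{zz}-4\xi_z^2-\tfrac14\varphi_{zz}^2-\tfrac14\varphi_{zzzz}.
\]

\begin{lem}\label{l:carleman}
Suppose that on $\mathcal C$
\begin{equation}\label{e:weight}
z^{-1}\le\varphi_z\le2\kappa,\qquad|\xi|\le1,\qquad|\varphi_{zz}|\le\tfrac18\varphi_z^2,\qquad q_\varphi\ge(2C_\Phi^2+1)z^{-2}.
\end{equation}
Then, provided the left side is finite,
\[
\iint_{\mathcal C}z^{-2}e^{2\varphi}\cE\le C\iint_{\mathcal B}z^{-2}e^{2\varphi}\cE,
\]
with $C$ independent of $\varphi$.
\end{lem}

\begin{proof}
In this proof norms and integrals are taken over space-time. The symmetric and antisymmetric parts of $e^\varphi(i\D_t+\frac12\Delta)e^{-\varphi}$ are
\[
\mathsf S=i\D_t+\tfrac12\Delta+\tfrac12\varphi_z^2,\qquad\mathsf A=-i\varphi_zD-\tfrac12\varphi_{zz},\qquad\text{where }D=-i\D_z-\xi.
\]
For smooth $f$ of compact support,
\begin{align*}
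\la[\mathsf S,\mathsf A]f,f\ra&=\int\left(\varphi_{tt}+\varphi_z^2\varphi_{zz}-\tfrac14\varphi_{zzzz}\right)|f|^2+2\varphi_{tz}\im(\bar f\D_zf)+\varphi_{zz}|\D_zf|^2\\
&=\int\left(q_\varphi+4\xi_z^2+\tfrac14\varphi_{zz}^2\right)|f|^2-2\varphi_z\xi_z\re(\bar fDf)+\varphi_{zz}|Df|^2.
\end{align*}
Here we used $\varphi_{tz}+\xi\varphi_{zz}=-\varphi_z\xi_z$. The middle term is at most $4\xi_z^2|f|^2+\frac14\varphi_z^2|Df|^2$ in absolute value. Also $\|\mathsf Af\|^2\ge\frac12\|\varphi_zDf\|^2-\frac14\|\varphi_{zz}f\|^2$. Therefore
\begin{equation}\label{e:carleman}
\|(\mathsf S+\mathsf A)f\|^2\ge\|\mathsf Af\|^2+\la[\mathsf S,\mathsf A]f,f\ra\ge\int q_\varphi|f|^2+\tfrac18\varphi_z^2|Df|^2.
\end{equation}

By mollification, \eqref{e:carleman} applies to $f=e^\varphi\chi_nu$, where
\[
\chi_n=\chi\Big(\frac t{2Lz}\Big)\Big(1-\chi\Big(\frac z{2z_1}\Big)\Big)\chi\Big(\frac zn\Big)1_{z>0}.
\]
The derivatives of $\chi_n$ are $\Oh(1/z)$, and are supported in $\mathcal B$ and in $\mathcal C\cap\{z\ge n/2\}$. So the left side of \eqref{e:carleman} is at most
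\[
2C_\Phi^2\|z^{-1}f\|^2+C\iint_{\mathcal B}z^{-2}e^{2\varphi}\cE+o(1)\qquad(n\to\infty).
\]
The first term is absorbed by the right side. Finally, $e^\varphi\D_z(\chi_nu)=iDf+(i\xi-\varphi_z)f$, so \eqref{e:weight} shows that the remainder of the right side also controls $z^{-1}e^\varphi\D_z(\chi_nu)$. Let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sharp}]
We first show that
\begin{equation}\label{e:sub}
\iint_{\mathcal C}z^{-2}e^{2az}\cE<\infty\qquad\text{for every }0<a<\kappa.
\end{equation}
Choose $\eps>0$ with $8\eps L^2\le1$ and $a(1+4\eps L^2)<\kappa$. Let $s=z+\eps t^2/z$. On $\mathcal C$ we have $z\le s\le\frac32z$, $\frac12\le s_z\le1$ and $s_{zz}\ge0$. Put
\[
k(r)=(1+r^\beta)^{-2/\beta},\qquad\beta=\min\left(1,\frac\eps{2\kappa^2}\right).
\]
Then $k(0)=1$, $k\le\min(1,r^{-2})$, $r|k'|\le\beta$ and $r^n|k^{(n)}|\le C_nk$. For large $\Lambda$ and any $R\ge1$, take
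\[
\varphi=\vartheta(s),\qquad\vartheta(s)=\Lambda\log s+a\int_0^sk(r/R)\,dr.
\]
Here $\xi=-s_t/s_z$ is a function of $t/z$, with $|\xi|\le8\eps L\le1$ and $t\xi\le0$. A computation gives
\[
\varphi_{tt}+2\xi\varphi_{tz}+\xi^2\varphi_{zz}=\frac{2\eps\vartheta'}z\Big(1-\frac{t\xi}z\Big)^2\ge\frac{2\eps\vartheta'}z,\qquad\varphi_z^2\varphi_{zz}\ge-(\vartheta')^2|\vartheta''|.
\]
If $z_1$ is large, depending on $\Lambda$, then $\vartheta'\le2\kappa$ and
\[
\vartheta'|\vartheta''|\le\Big(\frac\Lambda s+a\Big)\Big(\frac\Lambda{s^2}+\frac{a\beta}s\Big)\le\frac\eps z.
\]
Moreover $|\D_z^n\varphi|\le C_n\vartheta'z^{1-n}$ and $z\vartheta'\ge\frac23\Lambda$. Hence $q_\varphi\ge(\frac23\eps\Lambda-C)z^{-2}$, with $C$ independent of $\Lambda$ and $R$. So \eqref{e:weight} holds for all $R$, once $\Lambda$ and then $z_1$ are fixed large enough.

For each $R$ we have $e^\varphi\le C_Rz^\Lambda$, so Lemma \ref{l:squares} gives the finiteness needed in Lemma \ref{l:carleman}. Since $e^\varphi\le s^\Lambda e^{as}$, the same lemma bounds the integral over $\mathcal B$ uniformly in $R$. Letting $R\to\infty$ proves \eqref{e:sub}.

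Now let $\kappa/2\le a<\kappa$ and $R\ge1$, and take
\[
\varphi=az-\left(\alpha-\tfrac12\right)\log z-\log\Big(\frac zR+\frac Rz\Big)+\Lambda\frac{t^2}{z^2}.
\]
Uniformly in $a$ and $R$, we have $\varphi_z=a+\Oh_\Lambda(z^{-1})$, $\xi=\Oh_\Lambda(z^{-1})$ and $\xi_z=\Oh_\Lambda(z^{-2})$. Also $\varphi_{tt}=2\Lambda z^{-2}$ and $\varphi_{zz}\ge-Cz^{-2}$, with $C$ independent of $\Lambda$. Thus
\[
q_\varphi\ge(2\Lambda-C)z^{-2}-\Oh_\Lambda(z^{-3}),
\]
and \eqref{e:weight} holds again for large $\Lambda$ and $z_1$. The required finiteness follows from \eqref{e:sub} with a slightly larger $a$. By Lemma \ref{l:squares},
\[
\iint_{\mathcal B}z^{-2}e^{2\varphi}\cE\lesssim1+\int_0^\infty\Big(\frac zR+\frac Rz\Big)^{-2}\frac{dz}z\lesssim1.
\]
Apply Lemma \ref{l:carleman}, let $a\uparrow\kappa$, and keep only the region $R\le z\le2R$ on the left.
\end{proof}

\section{Proofs of Theorems \ref{t:collision}, \ref{t:potential} and \ref{t:match}}\label{s:final}

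We will use the following form of Carleman's similarity principle for the Cauchy-Riemann operator $\mathcal D=i\D_\tau-\kappa\D_\zeta$ on the half-plane $\mathbb H=\{(\tau,\zeta):\zeta>0\}$.

\begin{lem}\label{l:uc}
Let $g\in L^2_{\rm loc}(\mathbb H)$ solve $\mathcal Dg=bg$, with $b\in L^\infty_{\rm loc}(\mathbb H)$. Then $g$ is continuous. If $g$ vanishes on a nonempty open set, then $g\equiv0$. The same holds if $g$ tends uniformly to $0$ along a boundary interval near which $b$ is bounded.
\end{lem}

\begin{proof}
Let $B\subset\mathbb H$ be a disc or half-disc on which $b$ is bounded. The Cauchy transform gives a solution of $\mathcal D\theta=b1_B$ with $\theta\in W^{1,4}_{\rm loc}(\R^2)\subset C(\R^2)$. By ellipticity $g\in H^1_{\rm loc}$, and $e^{-\theta}g$ is a holomorphic function of $\zeta-i\kappa\tau$ in $B$. The claims follow from the identity theorem and Schwarz reflection.
\end{proof}

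\begin{proof}[Proof of Theorem \ref{t:match}]
By time reversal it suffices to treat the case $\mu_j^+=\mu$. Write $v=v_j^+$ and $\sigma^+=\sigma_j^+$. Call an incoming soliton a \emph{partner} if it has scale $\mu$ and velocity $v$. There is at most one. If it exists, we write $\sigma^-$ for its Coulomb phase.

\emph{The limiting equation.} For $(\tau,\zeta)\in\mathbb H$ and $y\in\R^2$, set
\[
t=R\tau,\qquad x=vt+(\sqrt R\,y,R\zeta),
\]
and
\[
F_R(\tau,\zeta,y)=R^{1-\alpha}e^{\kappa z}e^{-i(v\cdot x-|v|^2t/2+\kappa^2t/2)}u(t,x).
\]
By Proposition \ref{p:sharp}, $F_R$ is bounded in $L^2_{\rm loc}(\mathbb H;L^2(\R^2))$ as $R\to\infty$. It solves
\[
\Big(\mathcal D+\frac12\Delta_y+\frac1{2R}\D_\zeta^2\Big)F_R=R\Phi F_R.
\]
We have $|R\Phi|\le C_\Phi/\zeta$ by Lemma \ref{l:rapid}. By Proposition \ref{p:tails}, \eqref{e:hardy} and \eqref{e:shell}, $R\Phi$ converges pointwise for $\pm\tau>0$ to
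\[
\Phi_\infty(\tau,\zeta)=-\frac Z{(\zeta^2+\tau^2|v|^2)^{1/2}}-\sum_k\frac{2\mu_k^\pm}{(\zeta^2+\tau^2|v_k^\pm-v|^2)^{1/2}}.
\]
Choose a sequence $R\to\infty$ along which $F_R$ has a weak limit $F$ and the numbers $R^{i\sigma^\pm}$ converge. Then
\begin{equation}\label{e:limit}
\left(\mathcal D+\tfrac12\Delta_y\right)F=\Phi_\infty F\quad\text{on }\mathbb H\times\R^2.
\end{equation}

\emph{Boundary values.} Apply the same rescaling to the solitons $Q_k^0$, for $(\tau,\zeta,y)$ in a compact set on which $\tau\ne0$. A soliton whose velocity is not $v$, or whose scale exceeds $\mu$, tends to zero exponentially by \eqref{e:eta}. For the $j$th outgoing soliton, let $d^+$ be the $z$-component of $d_j$. Then \eqref{e:asympt} gives
\[
|x-a_j^0|=z-d^++\frac{|y|^2}{2\zeta}+o(1).
\]
Since $c_j$ lies in the plane $z=0$, we have $(b_j^0-v)\cdot(x-a_j^0)=o(1)$. The terms $v\cdot c_j\log t$ in the phase cancel, and
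\[
\gamma_j^0+b_j^0\cdot(x-a_j^0)=v\cdot x-\tfrac12|v|^2t+\tfrac12\kappa^2t+\sigma^+\log t+\mathrm{const}+o(1).
\]
For a partner we apply these formulas to $\bar u(-t)$. The complex conjugation turns the logarithmic term into $-\sigma^-\log|t|$. By \eqref{e:eta}, the rescaled sum of the solitons therefore converges, for $\pm\tau>0$, to
\[
F^\pm=C^\pm|\tau|^{\pm i\sigma^\pm}\zeta^{\alpha-1}e^{-\kappa|y|^2/2\zeta},\qquad|C^\pm|=c_\eta\mu^{1+\alpha}e^{\kappa d^\pm},
\]
except that $F^-=0$ if there is no partner.

After rescaling, the remainder in \eqref{e:tails} tends to zero where $\kappa\zeta<c_\beta|\tau|$. The inequality passes to the weak limit by convexity. Thus, for every $\beta>0$,
\begin{equation}\label{e:boundary}
|F-F^\pm|\le\beta|F^\pm|\quad\text{for }0<\kappa\zeta<\pm c_\beta\tau.
\end{equation}

\emph{Reduction to a scalar equation.} Choose a Schwartz function $\phi_0$ on $\R^2$ with $\hat\phi_0\in C_c^\infty$ and $\phi_0(0)=\kappa/2\pi$. Put $\phi_\zeta=e^{-\zeta\Delta_y/2\kappa}\phi_0$ and
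\[
g(\tau,\zeta)=\zeta^{-\alpha}\int F(\tau,\zeta,y)\phi_\zeta(y)\,dy.
\]
Since $\kappa\alpha=2\mu$, equation \eqref{e:limit} becomes
\begin{equation}\label{e:g}
\mathcal Dg=bg,\qquad b=\Phi_\infty+\frac{2\mu}\zeta.
\end{equation}
The coefficient $b$ is homogeneous of degree $-1$ and locally bounded on $\mathbb H$. It is also bounded near each boundary point with $\tau>0$, because the term $k=j$ of $\Phi_\infty$ has been cancelled. As $\zeta\downarrow0$, the function $\zeta^{-1}e^{-\kappa|y|^2/2\zeta}$ is $2\pi/\kappa$ times an approximate identity. Since $\beta$ is arbitrary in \eqref{e:boundary},
\begin{equation}\label{e:trace}
\lim_{\zeta\downarrow0}g(\tau,\zeta)=C^\pm|\tau|^{\pm i\sigma^\pm}\quad\text{locally uniformly for }\pm\tau>0.
\end{equation}

\emph{Conclusion.} Since $C^+\ne0$, we have $g\not\equiv0$. If there were no partner, \eqref{e:boundary} would make $g$ vanish on an open sector, contradicting Lemma \ref{l:uc}. So a partner exists, and $C^-\ne0$.

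For $s>0$, the function $g(s\tau,s\zeta)-s^{i\sigma^+}g(\tau,\zeta)$ solves \eqref{e:g}. By \eqref{e:trace} it tends to zero along the positive half of the boundary. By Lemma \ref{l:uc},
\begin{equation}\label{e:homog}
g(s\tau,s\zeta)=s^{i\sigma^+}g(\tau,\zeta)\quad\text{on }\mathbb H.
\end{equation}
Taking $\tau=-1$ and $\zeta\downarrow0$, we get $s^{-i\sigma^-}=s^{i\sigma^+}$ for all $s>0$. Hence $\sigma^-+\sigma^+=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:collision}]
By \eqref{e:pure} and the $H^1$ bound, the mass and the momentum of $u$ are $\sum2\mu_j^\pm$ and $\sum2\mu_j^\pm v_j^\pm$, for both signs. The convex hulls of the incoming and of the outgoing velocities therefore have a common point. If $N^\pm\le2$, these hulls are segments or points, so they lie in one plane.

After a Galilean transformation, the plane contains the origin and no velocity is zero. Theorem \ref{t:match} then gives $j,k$ with $\sigma_j^++\sigma_k^-=0$. Since $Z=0$, all terms of the sums in \eqref{e:sigma} are positive. Both sums must be empty, that is, $N^+=N^-=1$.
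\end{proof}

\begin{proof}[Proof of Theorem \ref{t:potential}]
The two velocities lie in a plane through the origin. Theorem \ref{t:match} gives $v^-=v^+=v$ and $2Z/|v|=0$. In its proof we then have $b=0$, and \eqref{e:homog} says that the holomorphic function $g$ is homogeneous of degree $0$. So $g$ is constant, $C^+=C^-$, and $d^+=d^-$. The $z$-axis may be taken to be any direction orthogonal to $v$. The incoming and outgoing asymptotic lines therefore coincide.
\end{proof}

\appendix

\section{Properties of $\eta$}\label{a:eta}

The function $\eta$ is smooth, and it decays exponentially together with all its derivatives \cite[Appendix A]{dv}. Newton's theorem for radial densities gives
\begin{equation}\label{e:shell}
(\Gamma\eta^2)(x)=\frac2{|x|}+\Oh(e^{-c|x|}),\qquad|x|\ge1,
\end{equation}
and this relation may be differentiated. With $r=|x|$, the equation for $\eta$ becomes
\[
(r\eta)''=\Big(2\lambda-\frac4r+\Oh(e^{-cr})\Big)r\eta.
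\]
The Liouville-Green approximation for the decaying solution \cite[Chapter 6]{olv} yields
\begin{equation}\label{e:eta}
\eta(x)=(c_\eta+o(1))\,r^{\alpha-1}e^{-\sqrt{2\lambda}\,r},\qquad\alpha=\frac2{\sqrt{2\lambda}},\quad c_\eta>0;
\end{equation}
see also Moroz-Van Schaftingen \cite{mvs}.

Finally, $L_-$ is a Schr\"odinger operator with essential spectrum $[\lambda,\infty)$, and $L_-\eta=0$ with $\eta>0$. Hence $0$ is its lowest eigenvalue, and this eigenvalue is simple and isolated.

\end{document}
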